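\documentclass[reqno]{amsart}
\usepackage{fullpage,mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\setenumerate{label=(\arabic*),nosep}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cnj}{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pd}{\partial}
\newcommand{\eb}{\bar e}
\newcommand{\bb}{\bar\beta}
\newcommand{\vac}{|0\rangle}
\newcommand{\ceq}{\coloneqq}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
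\title[Vertex algebras of complex reflection groups]{Free field realizations of $N=2$ vertex algebras associated with complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonetti, Meneghelli and Rastelli conjectured that each complex reflection group $\Gamma\subset GL(\h)$ gives rise to a simple, finitely strongly generated $N=2$ vertex algebra which embeds in a $\beta\gamma$--$bc$ system and has associated variety $(\h\oplus\h^*)/\Gamma$. We prove this for the groups $G(m,m,n)$, for all $m$ and $n$.

The algebra is defined for every $\Gamma$ as the joint kernel of screening operators in the chiral de Rham complex of $\h/\Gamma$. We show that the conjecture, up to a bijective normalization of the associated variety, follows from the simplicity of this kernel for the parabolic subgroups of rank two. In that form it holds for all Coxeter groups and for $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$.
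\end{abstract}
\maketitle

\section{Introduction}

A free field realization places a vertex algebra inside a system with elementary operator products, and screening operators supply equations for its image. They can therefore be used to construct vertex algebras whose operator products are unknown. Many such algebras are predicted by the correspondence with four-dimensional superconformal field theories \cite{BLLPRR}, in which the associated variety \cite{Ara} is expected to be the Higgs branch \cite{BR}.

We study the family proposed by Bonetti, Meneghelli and Rastelli. Let $\Gamma\subset GL(\h)$ be a complex reflection group with degrees $p_1,\dots,p_r$, where $r=\dim\h$, and put
\[
 \cM_\Gamma\ceq(\h\oplus\h^*)/\Gamma,\qquad c_\Gamma\ceq-3\sum_{i=1}^r(2p_i-1).
\]

\begin{cnj}[{\cite[\S1.1]{BMR}}]
The $\beta\gamma$--$bc$ system of rank $r$ contains a simple, finitely strongly generated conformal extension of the $N=2$ superconformal algebra of central charge $c_\Gamma$ whose associated variety is $\cM_\Gamma$.
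\end{cnj}

The model case $\Gamma=\Z_2$ is due to Adamovi\'c \cite{Ada}. Explicit generators were given in \cite{BMR} for cyclic groups, dihedral groups, Coxeter groups of rank three and $G(3,1,2)$, and a description by screening operators was anticipated there. Arakawa, Kuwabara and M\"oller constructed the algebra for the symmetric groups and identified its associated variety, using Hilbert schemes \cite{AKM}. For Weyl groups, gauge theory provides a candidate by BRST reduction \cite{BLLPRR}; see \cite{BG,He} for recent work on it. No such reduction is known for non-real groups. In particular, we know of no earlier construction for an irreducible non-real group of rank at least three. This includes the groups $G(m,m,n)$ with $m=3,4,6$ and $n\ge3$, which belong to the $N=3$ theories of \cite{GR,AT}.

Our approach is adapted from Iwane's realization of SUSY affine vertex algebras \cite{Iwa}. There, vector fields are lifted to a $\beta\gamma$--$bc$ system, where the normal-ordering anomalies cancel as in \cite{MSV}. Screening operators are then controlled by factorization through rank one, and the image is studied through leading terms on an arc space. We apply this scheme to the orbit space $X\ceq\h/\Gamma$, with reflection hyperplanes in place of simple roots. Let $\Omega(X)$ be the $\beta\gamma$--$bc$ system on $X$, and let $x_1,\dots,x_r$ be linear coordinates on $\h$. The screening currents are the multivalued one-forms $dx_k$, and we set
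\[
 W_\Gamma\ceq\bigcap_{k=1}^r\ker\,(dx_k)_{(0)}\subset\Omega(X).
\]
Let $\sigma$ be the map which sets all derivatives and all fermions to zero.

\begin{mainthm}[Proposition \ref{prp:N2} and Theorem \ref{thm:pos}]\label{A}
For every $\Gamma$, the algebra $W_\Gamma$ is a conformal extension of the $N=2$ superconformal algebra of central charge $c_\Gamma$. It is of CFT type, and $\sigma(W_\Gamma)\subset\C[\cM_\Gamma]$.
\end{mainthm}

The main difficulty is to produce enough elements of the kernel. The invariants on $\h$ visibly lie in $W_\Gamma$, whereas those on $\h^*$ need correction terms of high order. We show that these corrections exist if and only if $W_\Gamma$ is simple, and that the obstructions are detected in codimension two.

\begin{mainthm}[Proposition \ref{prp:real} and Theorem \ref{thm:red}]\label{B}
Assume that
\begin{equation}\tag{$*$}\label{star}
 W_{\Gamma'}\text{ is simple for every parabolic subgroup $\Gamma'\subset\Gamma$ of rank two.}
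\end{equation}
Then $W_\Gamma$ is simple. Condition \eqref{star} holds if each such $\Gamma'$ is real or reducible.
\end{mainthm}

The last hypothesis is satisfied by cyclic groups, by Coxeter groups and by $G(m,m,n)$. By the tables in \cite[Appendix C]{OT}, it is also satisfied by $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$.

\begin{mainthm}[Theorems \ref{thm:var} and \ref{thm:Gmmn}]\label{C}
Assume \eqref{star}. Then $W_\Gamma$ is finitely strongly generated and quasi-lisse, and $\sigma$ induces a finite, birational and bijective Poisson morphism $\cM_\Gamma\to X_{W_\Gamma}$ onto the associated variety. For $\Gamma=G(m,m,n)$ it is an isomorphism, so the conjecture holds for these groups.
\end{mainthm}

We do not prove the conjecture for all $\Gamma$. Two questions remain open: the simplicity of $W_\Gamma$ for irreducible non-real groups of rank two, and the normality of $X_{W_\Gamma}$ in general. We also do not discuss the $N=4$ structure expected for real groups.

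\subsection*{Organization}
Section \ref{s:pre} defines $W_\Gamma$ and its leading terms. Section \ref{s:one} treats cyclic groups and deduces Theorem \ref{A}. Section \ref{s:two} proves Theorem \ref{B}. Section \ref{s:var} establishes finite generation and computes the associated variety up to normalization. Section \ref{s:G} completes the case of $G(m,m,n)$.

\subsection*{Global notation and terminology}
\begin{itemize}[nosep]
\item Vertex algebras are superalgebras over $\C$, with translation operator $\pd$. CFT type means that the weight spaces are finite-dimensional, the weights lie in $\frac12\Z_{\ge0}$, and the weight zero space is $\C\vac$.
\item We write $C_2(V)=V_{(-2)}V$, $R_V=V/C_2(V)$ and $X_V=\Spec(R_V)_{\rm red}$. An algebra $V$ of CFT type is finitely strongly generated if and only if $R_V$ is finitely generated \cite{Li05}. It is quasi-lisse if, in addition, $X_V$ has finitely many symplectic leaves.
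\item The letter $H$ denotes a reflection hyperplane, with equation $\alpha_H$. A flat $\Lambda$ is an intersection of such hyperplanes. Its pointwise stabilizer $\Gamma_\Lambda$ is a parabolic subgroup, of rank $\operatorname{codim}\Lambda$.
\item We put $\ell_H=|\Gamma_H|$ and $\delta=\prod_H\alpha_H^{\ell_H-1}$. We write $\h^\circ$ for the complement of all the $H$, and $\h_\Lambda$ for the complement of those not containing $\Lambda$.
\end{itemize}

\section{Preliminaries: $\beta\gamma$--$bc$ systems on orbit spaces}\label{s:pre}

This section sets up the screening kernel and the two tools used throughout, \'etale base change and leading terms.

\subsection{The chiral de Rham complex}
Let $Y$ be a smooth affine variety with \'etale coordinates $\beta_1,\dots,\beta_r$. Its $\beta\gamma$--$bc$ system is
\[
 \Omega(Y)=\cO(Y)\otimes\C[\beta_{i,(-n-1)},\gamma_{i,(-n)},b_{i,(-n)},c_{i,(-n)}]_{n\ge1},
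 \qquad \gamma_i(z)\beta_j(w)\sim\frac{\delta_{ij}}{z-w}\sim c_i(z)b_j(w).
\]
Here $b_i,c_i$ are odd, and $\beta_{i,(-1)},\gamma_{i,(0)}$ act on $\cO(Y)$ as $\beta_i,\pd/\pd\beta_i$. Monomials stand for creation operators applied to a function. We write $g\cdot v$ for multiplication in the first factor. The field of $g\in\cO(Y)$ is
\begin{equation}\label{eq:taylor}
 g(z)=\sum_I\frac1{I!}\frac{\pd^{|I|}g}{\pd\beta^I}\cdot\bigl(\beta(z)-\beta_{(-1)}\bigr)^I .
\end{equation}
The odd derivation $d=(\sum_ib_i\gamma_i)_{(0)}$ satisfies $d\beta_i=b_i$, $dc_i=\gamma_i$ and $d^2=0$. By \cite{MSV}, the vertex algebra $\Omega(Y)$ and the derivation $d$ are independent of the coordinates and functorial for \'etale maps. The $b_i$ transform as $d\beta_i$, and the $c_i$ as $\pd/\pd\beta_i$. The operation $g\cdot v$ does depend on the coordinates.

On $X$ we take basic invariants $\beta_i$ of degree $p_i$ as coordinates. On $\h^\circ$ we take linear coordinates and write $x_k,y_k,\psi_k,\iota_k$ for $\beta_k,\gamma_k,b_k,c_k$. We put $\chi_k\ceq\pd\iota_k$.

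The \emph{ghost degree} counts the $b$'s minus the $c$'s. We also use the \emph{bidegree} $(e,\eb)$ given by
\[
\begin{array}{c|cccc|ccccc|c}
 &\beta_i&\gamma_i&b_i&c_i&x&y&\psi&\iota&\chi&\pd\\\hline
 e&p_i&1-p_i&p_i&1-p_i&1&0&1&0&1&1\\
 \eb&0&1&1&0&0&1&1&0&1&1
\end{array}
\]
The $n$-th product has bidegree $(-n-1,-n-1)$. The inclusion $\Omega(X)\subset\Omega(\h^\circ)$ preserves all three gradings.

\subsection{Screening operators}
\begin{dfn}
For $Y$ affine and \'etale over $X$, let $W(Y)$ be the joint kernel of the \emph{screening operators}
\[
 \psi_{k,(0)}\colon\Omega(Y)\longrightarrow\Omega(Y\times_X\h^\circ),\qquad k=1,\dots,r.
\]
We put $W=W_\Gamma\ceq W(X)$ and $\cU\ceq W(\h^\circ)$.
\end{dfn}

These are vertex subalgebras, since zero modes are derivations. As $\psi_{k,(0)}=\pd/\pd\iota_{k,(-1)}$, the algebra $\cU$ is generated by $\cO(\h^\circ)$ and the $y_k,\psi_k,\chi_k$. It is simple. Indeed, annihilation modes reduce a nonzero vector to a nonzero function, and $\cO(\h^\circ)$ has no nonzero proper ideal stable under the $y_{k,(0)}$. We have $\eb\ge0$ on $\cU$, and the part of $W$ with $\eb=0$ is $\cO(X)$.

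If $(\Gamma,\h)$ is a product, then $W$ is the corresponding tensor product. For the trivial group acting on a space $\Lambda$ we write $\cF(\Lambda)$ for $W$. It is freely generated by the fields $x,y,\psi,\chi$ of $\Lambda$.

\begin{lem}\label{lem:base}
We have $W(Y)=\cO(Y)\otimes_{\cO(X)}W$ and $R_{W(Y)}=\cO(Y)\otimes_{\cO(X)}R_W$. If $I$ is an ideal of $W$, then $\cO(Y)\otimes_{\cO(X)}I$ is an ideal of $W(Y)$.
\end{lem}

\begin{proof}
The modes of $\psi_k=\sum_i(\pd x_k/\pd\beta_i)b_i$ commute with multiplication by functions. The first equality follows by flatness.

For $a\in W$, the Leibniz rule writes $a_{(n)}(g\cdot v)$ as a finite sum of terms $g'\cdot Dv$, where $D$ is an iterated commutator of $a_{(n)}$ with the $\beta_{i,(-1)}$. Each $D$ is a sum of modes $a'_{(n')}$ with $a'\in W$ and $n'\le n$. By \eqref{eq:taylor}, the vectors $g_{(-1)}v-g\cdot v$ and $g_{(n)}v$, for $n\le-2$ and $v\in W(Y)$, lie in $\sum_{i,\,k\ge2}\beta_{i,(-k)}W(Y)$. The first has smaller degree in $\gamma$ than $v$. Hence $W(Y)$ is spanned by the $g_{(-1)}a$. These formulas show that $\cO(Y)\otimes I$ is stable under the modes of $\cO(Y)$ and $W$, so it is an ideal.

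Put $C=\cO(Y)\otimes C_2(W)$. The same formulas show that $g_{(-1)}C\subset C$, and that $a_{(n)}$ and $g_{(n)}$ map $W(Y)$ into $C$ for $n\le-2$. Expanding $(g_{(-1)}a)_{(-2)}$ gives $C_2(W(Y))\subset C$. The reverse inclusion holds because $g\cdot v\equiv g_{(-1)}v$ modulo $C_2(W(Y))$.
\end{proof}

For a flat $\Lambda$, the variety $Y_\Lambda\ceq\h_\Lambda/\Gamma_\Lambda$ is open in $\h/\Gamma_\Lambda$ and \'etale over $X$. For both $\Gamma$ and $\Gamma_\Lambda$, the screening equations on $\Omega(Y_\Lambda)$ say that the pullback to $\h^\circ$ lies in $\cU$. Therefore
\begin{equation}\label{eq:local}
 W_\Lambda\ceq W(Y_\Lambda)=\cO(Y_\Lambda)\otimes_{\cO(\h/\Gamma_\Lambda)}W_{\Gamma_\Lambda}.
\end{equation}
The $\cO(X)$-module $\Omega(X)$ is free, and the images of the $Y_H$ cover $X$ up to codimension two. Hence
\begin{equation}\label{eq:hartogs}
 W=\cU^\Gamma\cap\bigcap_HW_H .
\end{equation}

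\subsection{$N=2$ superconformal structure}
The vectors
\[
 J=\sum_i\bigl(p_i\beta_i\gamma_i+(p_i-1)b_ic_i\bigr),\quad
 G^+=\sum_i\bigl(p_i\beta_i\pd c_i+(p_i-1)(\pd\beta_i)c_i\bigr),\quad
 G^-=\sum_ib_i\gamma_i
\]
generate the standard $N=2$ superconformal structure of central charge $c_\Gamma$ on $\Omega(X)$ \cite{BMR}. It satisfies $L_{-1}=\pd$, $L_0=(e+\eb)/2$, $J_{(0)}=e-\eb$ and $L_1J=0$.

\begin{prp}\label{prp:N2}
The vectors $J$ and $G^\pm$ lie in $W$. Moreover, $G^+=\sum_kx_k\chi_k$, and $J-\sum_kx_ky_k$ involves only $x$ and its derivatives.
\end{prp}

\begin{proof}
We have $\sum p_i\beta_ic_i=\sum x_k\iota_k$ and $\sum(\pd\beta_i)c_i=\sum(\pd x_k)\iota_k$. This gives the formula for $G^+$, and also $J=d(\sum x_k\iota_k)-\sum b_ic_i$. The vector $\sum\psi_k\iota_k-\sum b_ic_i$ has ghost degree zero and commutes with all $x_k,\psi_k$. So it involves only $x$ and its derivatives, which proves the assertion on $J$. Finally $G^-=dJ$, and $d$ anticommutes with the screening operators.
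\end{proof}

In particular, all ideals of $W$ are bigraded.

\subsection{Leading terms}
Let $\cP=\cP(\h)$ be the free supercommutative algebra on $\pd^nx_k,\pd^ny_k,\pd^n\psi_k,\pd^n\chi_k$ ($n\ge0$). It is the algebra of functions on the arc space of $T^*\h\times\Pi T^*\h$. Let $\cP^\circ$ and $\cP_\Lambda$ be its localizations over $\h^\circ$ and $\h_\Lambda$. The creation operators identify $\cU$ with $\cP^\circ$ as a $\Gamma$-module.

The \emph{twist} is the grading in which $x,y$ have degree $0$, the fields $\psi,\chi$ have degree $\frac12$, and $\pd$ has degree $1$. It is at most $\eb$, and it is an integer in ghost degree zero. Let $\cU^{\ge k}$ be the part of twist at least $k$. The \emph{leading term} of a vector is its nonzero component of lowest twist. For a subspace $V\subset\cU$, we write $\gr V\subset\cP^\circ$ for the span of the leading terms.

By the Wick formula, the terms of an $n$-th product with $j$ contractions raise the total twist by $j-n-1$. Thus
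\begin{equation}\label{eq:twist}
 (\cU^{\ge k})_{(-1)}\cU^{\ge l}\subset\cU^{\ge k+l},\qquad
 (\cU^{\ge k})_{(n)}\cU^{\ge l}\subset\cU^{\ge k+l-n}\quad(n\ge0).
\end{equation}
The lowest components are given by the product of $\cP^\circ$ and by single contractions, respectively. In any system of coordinates, the operation $g\cdot v$ multiplies leading terms by $g$.

We write $\sigma(a)\in\cO(\h^\circ)[y]$ for the component of twist zero. The map $\sigma$ kills $C_2(\cU)$. It takes the $(-1)$-st product to the product and the $0$-th product to the Poisson bracket.

If $a\in\cU$ has $\eb(a)=n$, then $o(a)\ceq a_{(n-1)}$ acts on $\cO(\h^\circ)$. It is a differential operator of order at most $n$, with symbol $\sigma(a)$ in order $n$. For a function $g$ we have $o(g_{(-1)}a)=g\,o(a)$.

\section{Reduction to rank one}\label{s:one}

We first solve the screening equation for cyclic groups. Formula \eqref{eq:hartogs} then transfers the results to all $\Gamma$.

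\subsection{Cyclic groups}
Let $\Gamma=\Z_\ell$ act on $\h=\C$, with $\ell\ge2$ and $\beta=x^\ell$. The Euler vector field lifts to $\theta\ceq d(x\iota)=xy+\psi\iota\in\Omega(X)$. Put
\[
 K\ceq\pd-\theta_{(-1)},\qquad \bb\ceq(-K)^{\ell-1}d(x^{1-\ell}\iota).
\]
The operator $K$ commutes with $d$. Since $x^{1-\ell}\iota=\ell c$, we have $\bb\in\Omega(X)$.

\begin{prp}\label{prp:bar}
The vector $\bb$ lies in $W$ and has bidegree $(0,\ell)$. It satisfies $\sigma(\bb)=y^\ell$ and $o(\bb)=x^{1-\ell}\pd_x^\ell x^{\ell-1}$.
\end{prp}

\begin{proof}
The commutator formula gives
\begin{equation}\label{eq:K}
 [K,(x^\mu)_{(n)}]=-(n+\mu)(x^\mu)_{(n-1)}\qquad(\mu\in\Z).
\end{equation}
Taking $\mu=1$ and applying $d$, we get $[K,\psi_{(0)}]=-\psi_{(-1)}$ and $[K,\psi_{(-1)}]=0$. For a function $g$ we have $\theta_{(-1)}g=xgy+\pd g+g\psi\iota$, so $Kg=-xgy-g\psi\iota$. With $g=x^{1-\ell}$ this yields
\[
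 \psi_{(0)}K^{\ell-1}(g\iota)=K^{\ell-2}\bigl(Kg+(\ell-1)g\psi\iota\bigr)=-K^{\ell-2}d(x^{2-\ell}\iota).
\]
The right-hand side is killed by $d$. Hence $\psi_{(0)}\bb=0$. The bidegree and $\sigma(\bb)$ are immediate.

Put $v_n=(-K)^nd(g\iota)$. By \eqref{eq:K} and induction, $(x^\mu)_{(k)}v_n=0$ for $k>n$, and
\[
 (x^\mu)_{(n)}v_n=(-1)^{n+1}\mu(\mu+1)\cdots(\mu+n)\,x^{\mu-\ell}.
\]
Skew-symmetry now gives $\bb_{(\ell-1)}x^\mu=\mu(\mu+1)\cdots(\mu+\ell-1)x^{\mu-\ell}$.
\end{proof}

In particular, $\sigma(W)$ contains $x^\ell$, $xy$ and $y^\ell$, which generate $\C[x,y]^\Gamma$.

\begin{prp}\label{prp:cyc}
For $\Gamma=\Z_\ell$ we have $\gr W\subset\cP$, and $\delta\,o(a)\,\delta^{-1}$ has polynomial coefficients for all homogeneous $a\in W$.
\end{prp}

\begin{proof}
We first note that $W$ is simple. By Lemma \ref{lem:base} and the simplicity of $\cU$, a nonzero ideal contains a power of $\beta$. Applying $o(\bb)$ repeatedly, we see that it contains $\vac$.

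We next prove that $e\ge0$ on $W$. Let $\langle0|$ be the projection onto the part $\C\vac$ of bidegree $(0,0)$. The part of $\Omega(X)$ of bidegree $(1,1)$ and ghost degree zero is spanned by $J$ and $bc$, and $bc\notin W$. Hence $\langle0|L_1=0$ on $W$. Suppose that $a\ne0$ has $e(a)<0$. Since $L_1$ lowers both degrees, we may assume $L_1a=0$. By simplicity there is a homogeneous $v\in W$ with $\langle0|v(z)a\ne0$. Choose one with $\eb(v)$ minimal, and let $h_v,h_a$ be the weights. Then
\[
 0=\langle0|[L_1,v(z)]a=(h_v-h_a)\,z\,\langle0|v(z)a+\langle0|(L_1v)(z)a .
\]
The last term vanishes, so $h_v=h_a$. The $J_{(0)}$-eigenvalues of $v$ and $a$ are opposite. Thus $\eb(v)=e(a)<0$, which is impossible.

The operator $\bb_{(0)}$ lowers $e$, so it is locally nilpotent on $W$. On leading terms it acts as $\sum_{n\ge0}\pd^n(\ell y^{\ell-1})\,\pd/\pd(\pd^nx)$. This raises the order of any pole at $x=0$. Hence leading terms have no poles.

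Likewise, $[o(\bb),o(a)]$ is a combination of the $o(\bb_{(n)}a)$ with $n\ge0$, and each $\bb_{(n)}$ lowers $e$. Thus a power of $\operatorname{ad}\pd_x^\ell$ kills $\delta\,o(a)\,\delta^{-1}$. But $\operatorname{ad}\pd_x^\ell$ raises the order of any pole in the coefficients by $\ell$.
\end{proof}

\subsection{Arbitrary groups}
By \eqref{eq:local}, $W_H$ is a localization of $W_{\Z_{\ell_H}}\otimes\cF(H)$. Hence $\gr W_H$ is the corresponding localization of $\gr W_{\Z_{\ell_H}}\otimes\cP(H)$, and
\begin{equation}\label{eq:grH}
 \C[x,y]^{\Gamma_H}\subset\gr W_H\subset\cP_H^{\Gamma_H}.
\end{equation}

\begin{thm}\label{thm:pos}
For every $\Gamma$ we have $\gr W\subset\cP^\Gamma$. In particular, $e\ge0$ on $W$, the algebra $W$ is of CFT type, and $\sigma(W)\subset\C[\cM_\Gamma]$. If $a\in W$ is homogeneous with $e(a)=0$, then $\sigma(a)=f(y)$ for an invariant $f$, and $o(a)=\delta^{-1}f(\pd_x)\,\delta$.
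\end{thm}

\begin{proof}
The inclusion follows from \eqref{eq:hartogs} and \eqref{eq:grH}. By Proposition \ref{prp:cyc}, for $a\in W_H$ the operator $\delta\,o(a)\,\delta^{-1}$ has no pole along $H$. So for $a\in W$ it has polynomial coefficients. If $a$ has bidegree $(0,n)$, this operator has order at most $n$ and lowers degrees by $n$. It therefore has constant coefficients and is determined by its symbol.
\end{proof}

Let $W_{j,\bullet}$ be the part of $W$ with $e=j$. The part of $\cP$ with $e=0$ is $\C[y]$, so $\sigma$ embeds $W_{0,\bullet}$ in $\C[y]^\Gamma$.

\begin{thm}\label{thm:simple}
The algebra $W$ is simple if and only if $\sigma(W_{0,\bullet})=\C[y]^\Gamma$. In this case each operator $\beta_{i,(p_i-1)}$ is surjective on $W$.
\end{thm}

\begin{proof}
Assume the equality, and let $I$ be a nonzero ideal. By Lemma \ref{lem:base} and the simplicity of $\cU$, it contains a nonzero homogeneous $g\in\cO(X)$. Choose $g$ of least degree. By Theorem \ref{thm:pos}, $f(\pd_x)(\delta g)=0$ for all invariants $f$ of positive degree. Thus $\delta g$ is harmonic. The harmonic polynomials are complementary to the ideal generated by the invariants of positive degree. Hence $g$ is constant and $I=W$.

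Conversely, let $W$ be simple. We may assume that $\Gamma$ is irreducible and nontrivial. The part of $W$ of bidegree $(1,1)$ is then $\C J$, and $L_1$ kills all vectors of weight one. A vertex algebra of CFT type with this property has a nonzero invariant bilinear form (\cite{Li94}; see \cite[\S2.1]{BG} for the super version). Its radical is an ideal, so the form is nondegenerate. It pairs the bidegrees $(0,n)$ and $(n,0)$, and comparing dimensions gives the equality. Finally, $\beta_i$ is primary of weight $p_i/2$. So $\beta_{i,(p_i-1)}$ is, up to a nonzero scalar, the adjoint of the injective operator $\beta_{i,(-1)}$.
\end{proof}

\section{Reduction to rank two}\label{s:two}

In this section we lift the invariants in $y$ by successive approximation. The use of one condition per hyperplane, together with a locally nilpotent operator, is modelled on the theory of Baker--Akhiezer functions \cite{CFV}.

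\subsection{Real groups}
\begin{prp}\label{prp:real}
If $\Gamma$ is real or a product of cyclic groups, then $W$ is simple.
\end{prp}

\begin{proof}
For products of cyclic groups, apply Proposition \ref{prp:bar} and Theorem \ref{thm:simple}. For $\ell=2$, the gradings show that
\[
 -K(x^{-1}\iota)=y\iota+A\,x^{-1}\chi+B\,\iota\,\pd(x^{-1})
\]
with constants $A,B$. Now let $\Gamma$ be real. Use orthonormal coordinates, and write $\alpha_H=(n_H,\cdot)$ for a unit vector $n_H$. Put
\[
 \xi=\sum_H\frac{n_H}{\alpha_H},\qquad u=\sum_k\bigl(y_k\iota_k+A\,\xi_k\chi_k+B\,\iota_k\pd\xi_k\bigr).
\]
Then $du=\sum_ky_k^2+\sum_H(\bb_H-y_H^2)$, where $\bb_H$ and $y_H$ are the rank-one vectors in the direction $n_H$. So $du\in\cU^\Gamma$.

Fix $H$ and take $x_1=\alpha_H$. The vector field $\xi'=\xi-n_H/\alpha_H$ is $\Gamma_H$-invariant and regular on $\h_H$. It is therefore an $\cO(Y_H)$-combination of $x_1\pd_{x_1},\pd_{x_2},\dots,\pd_{x_r}$. Since $x_1\iota_1$ and $x_1\chi_1$ lie in $\Omega(Y_H)$, so do $\sum\xi'_k\iota_k$, $\sum\xi'_k\chi_k$ and $\sum\iota_k\pd\xi'_k$. The remaining terms of $u$ are $-K(x_1^{-1}\iota_1)+\sum_{k>1}y_k\iota_k$, which also lie in $\Omega(Y_H)$.

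By \eqref{eq:hartogs}, $du\in W$. If $f\in\cO(X)$ has degree $p$, then $((du)_{(0)})^pf$ lies in $W_{0,\bullet}$ and has $\sigma$-image $2^pp!\,f(y)$. Apply Theorem \ref{thm:simple}.
\end{proof}

\subsection{Approximate solutions}
\begin{dfn}
A vector $a\in\cU^\Gamma$ is \emph{$k$-regular} if for each $H$ we can write $a=a_H+r_H$ with $a_H\in W_H$ and $r_H\in\cU^{\ge k}$. The component $\rho_H$ of $r_H$ of twist $k$ is the \emph{defect} along $H$.
\end{dfn}

The defect is $\Gamma_H$-invariant and is determined modulo $\gr W_H$. By averaging, we always choose the family $(\rho_H)$ equivariantly. From \eqref{eq:grH} we obtain:
\begin{equation}\label{eq:lead}
 \text{if the leading term of a $k$-regular vector has twist $<k$, then it lies in $\cP$.}
\end{equation}

We need a description of $\cP_H^{\Gamma_H}/\gr W_H$. Put $Q\ceq\cP(\C)^{\Z_\ell}/\gr W_{\Z_\ell}$, where $\ell=\ell_H$. Since $W_{\Z_\ell}[\beta^{-1}]=\cU^{\Z_\ell}$, multiplication by $\beta$ is locally nilpotent on $Q$. Inverting a function on $\h/\Gamma_H$ then has the same effect as inverting its restriction to $H$. Hence
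\begin{equation}\label{eq:Q}
 \cP_H^{\Gamma_H}/\gr W_H=\bigl(Q\otimes\cP(H)\bigr)\otimes_{\cO(H)}\cO(H\cap\h_H).
\end{equation}
The image of $\cP^{\Gamma_H}$ is the free $\cO(H)$-module $Q\otimes\cP(H)$.

\begin{prp}\label{prp:poly}
Assume \eqref{star} and that $\Gamma$ has rank at least two. If $a$ is $k$-regular, then there is $u\in(\cP^\circ)^\Gamma$ of twist $k$ such that the defects of $a-u$ can be chosen in $\cP$.
\end{prp}

\begin{proof}
\emph{Step 1: the case $\dim\h=2$.}
We may assume that $a$ is homogeneous. Choose a nonconstant homogeneous $f\in\C[y]^\Gamma$ which vanishes on none of the lines $(\h^*)^{\Gamma_H}$. By Theorem \ref{thm:simple}, it lifts to $\tilde f\in W_{0,\bullet}$. The operator $D=\tilde f_{(0)}$ preserves $\cU^\Gamma$, the $W_H$ and the twist filtration. On leading terms it acts as
\[
 D_0=\sum_i\frac{\pd f}{\pd y_i}\frac{\pd}{\pd x_i}+D_1,\qquad
 D_1=\sum_{i,\,n\ge1}\pd^n\Bigl(\frac{\pd f}{\pd y_i}\Bigr)\frac{\pd}{\pd(\pd^nx_i)} .
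\]
For large $N$, the $k$-regular vector $D^Na$ has $e<0$. By \eqref{eq:lead}, it lies in $\cU^{\ge k}$. Its component $v\in\cP^\circ$ of twist $k$ satisfies
\begin{equation}\label{eq:v}
 D_0^N\rho_H\equiv v\pmod{\gr W_H}\qquad\text{for all }H.
\end{equation}

Let $E$ be the cokernel of $\cP^\circ\to\bigoplus_H\cP^\circ/\cP_H$. Then $E=H^1(\h\setminus0,\cO)\otimes_{\cO(\h)}\cP$. The first factor is free of rank one over $\C[\pd_{x_1},\pd_{x_2}]$. Filter $E$ by the order in $\pd_x$. The top part of $D_0$ is multiplication by the non-zero-divisor $\sum_i(\pd f/\pd y_i)\pd_{x_i}$, so $D_0$ is injective on $E$. By \eqref{eq:v}, the class of $(\rho_H)$ in $E$ vanishes. Thus there is $u\in\cP^\circ$, which we may take invariant and of twist $k$, with $\rho_H-u\in\cP_H$ for all $H$.

Replace $a$ by $a-u$. Now $v$ in \eqref{eq:v} lies in every $\cP_H$, hence in $\cP$. Fix $H$, and take coordinates with $x_1=\alpha_H$ and $x_2$ fixed by $\Gamma_H$. The operator $D_0$ acts on \eqref{eq:Q}, which is $(Q\otimes\cP(H))[x_2^{-1}]$. Suppose that the class of $\rho_H$ has a pole of order $j\ge1$ at $x_2=0$. Then the coefficient of $x_2^{-j-1}$ in $D_0\rho_H$ is $-j\,\pd f/\pd y_2$ times the coefficient of $x_2^{-j}$ in $\rho_H$. By the choice of $f$, the polynomial $\pd f/\pd y_2$ is monic in $y_2$ up to a nonzero scalar, so it acts injectively. Hence $D_0^N\rho_H$ has a pole, contradicting \eqref{eq:v}. Therefore $\rho_H\in\cP+\gr W_H$.

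\emph{Step 2: localization at a flat.}
Let $\Lambda$ be a flat of codimension two, and write $\h=\h'\oplus\Lambda$ as a $\Gamma_\Lambda$-module. Let $\cU'$ and $W'_H$ be the algebras attached to $(\Gamma_\Lambda,\h')$. By Lemma \ref{lem:base}, for $H\supset\Lambda$ the algebras $\cU$ and $W_H$ are obtained from $\cU'\otimes\cF(\Lambda)$ and $W'_H\otimes\cF(\Lambda)$ by inverting $g=\prod_{H\not\supset\Lambda}\alpha_H^{\ell_H}$. Multiply $a$ and the $a_H$ by a large power of $g$, and expand in the monomial basis of $\cF(\Lambda)$. The coefficient of a monomial of twist $t$ is $(k-t)$-regular for $(\Gamma_\Lambda,\h')$. Applying Step 1 and dividing by the power of $g$, we find $u_\Lambda\in\cP^\circ$ of twist $k$ with
\begin{equation}\label{eq:uL}
 \rho_H-u_\Lambda\in\cP_\Lambda+\gr W_H\qquad\text{for all }H\supset\Lambda.
\end{equation}

\emph{Step 3: gluing.}
The open sets $\h_\Lambda$ of Step 2 cover the complement of a closed subset $Z$ of codimension at least three. By \eqref{eq:uL}, $u_\Lambda-u_{\Lambda'}$ is regular on $\h_\Lambda\cap\h_{\Lambda'}$. Since $H^1(\h\setminus Z,\cO)=0$, there is $u\in\cP^\circ$ of twist $k$ with $\rho_H-u\in\cP_H$ for all $H$. After averaging, $u$ is invariant. For each $\Lambda$, the difference $u-u_\Lambda$ has no pole along a hyperplane containing $\Lambda$, so it lies in $\cP_\Lambda$. By \eqref{eq:uL}, the class of $\rho_H-u$ in \eqref{eq:Q} has no pole along any of the divisors $\Lambda\subset H$. It therefore lies in $Q\otimes\cP(H)$.
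\end{proof}

Proposition \ref{prp:poly} gives the following \emph{lifting procedure}. Let $F\in\C[\cM_\Gamma]$ be bihomogeneous, and work in the bidegree of $F$ and in ghost degree zero. By \eqref{eq:grH}, $F$ is $1$-regular. Given a $k$-regular $a$ with $k\ge1$ and $\sigma(a)=F$, we modify $a$ in twist $k$ so that its defects are polynomial. If they can be made to lie in the $\gr W_H$, then $a$ is $(k+1)$-regular. Once $k>\eb(F)$, we have $a\in W$ by \eqref{eq:hartogs}.

\begin{thm}\label{thm:red}
If \eqref{star} holds, then $W_\Gamma$ is simple.
\end{thm}

\begin{proof}
Groups of rank at most one are covered by Proposition \ref{prp:real}. Otherwise, apply the lifting procedure to $F\in\C[y]^\Gamma$. A polynomial defect has $e=0$ and positive twist, so it is zero. Thus $F\in\sigma(W_{0,\bullet})$, and Theorem \ref{thm:simple} applies.
\end{proof}

\section{The associated variety}\label{s:var}

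Base change describes $R_W$ away from the origin of $X$. At the origin we argue with functionals on $W$, localized at a single mode of a basic invariant. For another use of localized modules in computing associated varieties, see \cite{ADS}.

\subsection{Growth of fields at infinity}
Write $a[t]\ceq a_{(-t-1)}$ for the coefficient of $z^t$ in $a(z)$. It shifts the bidegree by $(e(a)+t,\eb(a)+t)$. We have $(\pd a)[t]=(t+1)a[t+1]$ and
\begin{align}
 [a[t],b[u]]&=\sum_{n\ge0}\binom{-t-1}{n}(a_{(n)}b)[t+u+n+1],\label{eq:comm}\\
 (a_{(-1)}b)[t]&=\sum_{u\ge0}a[u]b[t-u]\pm\sum_{u<0}b[t-u]a[u].\label{eq:nop}
\end{align}
In this section $a,b$ denote arbitrary homogeneous elements of $W$. A \emph{right module} is a space on which the modes act from the right, subject to these relations and to $\vac[t]=\delta_{t,0}$, such that $\varphi\,a[t]=0$ for $t\gg0$ for each vector $\varphi$. The graded dual $W^\vee$ is an example.

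Fix real numbers $s,s'$ with $\kappa\ceq1+s+s'\ge0$, and put $\lambda(a)\ceq s\,e(a)+s'\eb(a)$. The \emph{excess} of $a[t]$ is $t-\lambda(a)$. Each term on the right of \eqref{eq:comm} has excess at least $\kappa$ plus the sum of the two excesses on the left. We say that $a$ is \emph{bounded at $\varphi$} if its modes of positive excess kill $\varphi$. For a right module $M$, let $M(s,s')$ be the space of vectors at which every $a$ is bounded.

\begin{lem}\label{lem:bound}
Let $M$ be a right module.
\begin{enumerate}
\item Let $\beta$ be one of the $\beta_i$. Assume that $\lambda(\beta)\in\Z$ and that $g=\beta[\lambda(\beta)]$ is injective on $M$. Let $\Sigma\ni\beta$ be a set of homogeneous vectors which, together with $\beta^{-1}$, generates $R_W[\beta^{-1}]$. If $\Sigma$ is bounded at $\varphi$, then $\varphi\in M(s,s')$.
\item If $\kappa>0$, then $R_W$ acts on $M(s,s')$. Here $a$ acts as $a[\lambda(a)]$ if $\lambda(a)\in\Z$, and as zero otherwise.
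\end{enumerate}
\end{lem}

\begin{proof}
If $a$ is bounded at $\varphi$, then so is $\pd a$. If $a$, $b$ and all $a_{(n)}b$ with $n\ge0$ are bounded, then so is $a_{(-1)}b$. Indeed, if \eqref{eq:nop} has positive excess, then each term has a factor of positive excess. Moving that factor to the left produces modes of the $a_{(n)}b$ of positive excess.

(1) Suppose inductively that all vectors with $\eb<n$ are bounded. By the above, in degree $\eb=n$ the elements of $C_2(W)$ and the monomials in $\Sigma$ are bounded. So for each $a$ with $\eb(a)=n$, some $(\beta_{(-1)})^Na$ is bounded. It remains to show that $a$ is bounded whenever $\beta_{(-1)}a$ is. If not, take the largest $t$ with $\varphi\,a[t]\ne0$, so that $t>\lambda(a)$. Apply \eqref{eq:nop} for $(\beta_{(-1)}a)[t+\lambda(\beta)]$ to $\varphi$. The factors may be reordered, by induction. The terms with $u>\lambda(\beta)$ vanish since $\beta$ is bounded, and those with $u<\lambda(\beta)$ vanish by the choice of $t$. We get $\varphi\,a[t]g=0$, a contradiction.

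(2) By \eqref{eq:comm}, the modes of excess zero preserve $M(s,s')$. On this space, two modes whose excesses sum to zero supercommute. So if \eqref{eq:nop} has excess zero, only a term with $u=\lambda(a)$ can act nontrivially. Finally, the mode of $\pd a$ of excess zero is a multiple of a mode of $a$ of excess $\kappa$.
\end{proof}

\subsection{Slopes}
In this subsection and the next, we assume that $W$ is simple and that
\begin{equation}\label{eq:hyp}
 \text{each $R_W[\beta_i^{-1}]$ is a finitely generated algebra on which $\sigma$ has nilpotent kernel.}
\end{equation}
By Theorem \ref{thm:simple}, there are $\bb_i\in W$ of bidegree $(0,p_i)$ lifting basic invariants in $y$. They commute with each other, because $e\ge0$. The algebra $\sigma(W)\subset\C[\cM_\Gamma]$ is finite over $B\ceq\C[\beta_1,\dots,\beta_r,\bb_1,\dots,\bb_r]$. Hence $R_W[\beta_i^{-1}]$ is a finite $B[\beta_i^{-1}]$-module.

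Fix a nonprincipal ultrafilter on the positive integers; ``almost all $k$'' refers to it. Consider the sequences $\varphi=(\varphi_k)$ of linear functionals on $W$ with the following property: for each $a$ there is $t_0$ such that, for almost all $k$, we have $\varphi_k\circ a[t]=0$ for all $t>t_0$. Identify sequences that agree for almost all $k$. The resulting space $\mathbb W$ is a right module, since the uniform bound $t_0$ makes \eqref{eq:nop} a finite sum.

For $0\ne\varphi\in\mathbb W$, define the \emph{slope}
\[
 s(\varphi)\ceq\max\{t/p_i\mid \varphi\,\beta_i[t]^N\ne0\text{ for all }N\}.
\]
Define $\bar s(\varphi)\ge-\infty$ in the same way from the $\bb_i$. By Theorem \ref{thm:simple}, $\beta_i[-p_i]$ acts injectively on functionals. So the maximum exists and $s(\varphi)\ge-1$.

The adjoint action of a mode of $\beta_i$ or $\bb_i$ is locally nilpotent, by \eqref{eq:comm} and $e,\eb\ge0$. So the vectors killed by a power of such a mode form a submodule.

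\begin{lem}\label{lem:key}
Let $0\ne\varphi\in\mathbb W$ generate the submodule $M$. Let $s=s(\varphi)$ and $s'\ge\max(\bar s(\varphi),-1-s)$. For every finite set $S$ of homogeneous vectors, there is $0\ne\varphi'\in M$ at which $S$ is bounded. If the $\varphi_k$ are bihomogeneous, the $\varphi'_k$ may be taken bihomogeneous, with bidegrees differing from those of the $\varphi_k$ by a constant.
\end{lem}

\begin{proof}
Choose $i$ such that $g=\beta_i[sp_i]$ is not nilpotent on $\varphi$. Let $\bar M\ne0$ be the quotient of $M$ by its $g$-power torsion. Choose a finite set $\Sigma$ as in Lemma \ref{lem:bound}(1) whose elements with $\eb=0$ are $\beta_1,\dots,\beta_r$. We claim that $\bar M(s,s')\ne0$.

The modes $\beta_j[t]$ with $t>sp_j$ commute and are locally nilpotent, and all but finitely many kill $\varphi$. So they have a nonzero joint kernel in $\bar M$. By Lemma \ref{lem:bound}(1), $\bar M(s,s'')\ne0$ for large $s''$. This space depends only on the integer parts of the $\lambda(a)$, $a\in\Sigma$. Hence there is a least $s''\ge s'$ for which it is nonzero.

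Suppose that $s''>s'$. Then $R_W$ acts on $\bar M(s,s'')$. The element $\beta_i$ acts injectively, and the $\bb_j$ act locally nilpotently because $s''>\bar s(\varphi)$. The degree $\eb$ is bounded on $R_W[\beta_i^{-1}]/(\bb_1,\dots,\bb_r)$. So for $a\in\Sigma$ with $\eb(a)>0$, a power of $\beta_ia$ lies in the ideal $(\bb_1,\dots,\bb_r)$ of $R_W$. Thus these $a$ act locally nilpotently and have a nonzero joint kernel. By Lemma \ref{lem:bound}(1), this kernel lies in $\bar M(s,s''-\epsilon)$ for small $\epsilon>0$. This contradiction proves the claim.

Let $\varphi''\in M$ lift a nonzero vector of $\bar M(s,s')$. Enlarge $S$ so that its span is stable under the $\beta_{i,(n)}$, $n\ge0$. It stays finite, as these operators lower $\eb$. The span of the modes of $S$ of positive excess is then stable under $\operatorname{ad}g$, which is nilpotent on it. These modes map $\varphi''$ to a finite-dimensional space of $g$-power torsion vectors. Hence $\varphi'=\varphi''g^N$ works for large $N$. In the bihomogeneous case, $M$ is graded by the shift of bidegree, and all choices can be made homogeneous.
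\end{proof}

\subsection{Finite generation and the nilradical}
\begin{prp}\label{prp:fin}
The algebra $R_W$ is a finite $B$-module.
\end{prp}

\begin{proof}
Call $0\ne\varphi\in\mathbb W$ \emph{large} if the $\varphi_k$ are bihomogeneous, their weights tend to infinity along the ultrafilter, and $s(\varphi),\bar s(\varphi)<0$. Suppose that the proposition fails. Then the quotient of $R_W$ by the $\beta_i$ and $\bb_i$ is infinite-dimensional, and homogeneous functionals on it give a large vector. The slopes of large vectors lie in a finite subset of $[-1,0)$. Choose a large $\varphi$ with $s=s(\varphi)$ minimal.

Suppose first that $s>-1$. Choose $s'<0$ as allowed in Lemma \ref{lem:key}. Let $S$ be a finite set of homogeneous vectors whose span is stable under all $\beta_{j,(n)}$ with $n\ge0$. Put
\[
 W_S\ceq W\Big/\sum_{a\in S,\ t>\lambda(a)}a[t]W .
\]
Let $\varphi'$ be given by Lemma \ref{lem:key}. Beyond the uniform bound, the boundedness of $S$ consists of finitely many equations. So almost all $\varphi'_k$ factor through $W_S$, which is therefore infinite-dimensional.

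The commuting operators $g_j=\beta_j[sp_j]$, for those $j$ with $sp_j\in\Z$, act on $W_S$. They raise $e$, since $s>-1$. They lower $\eb$, since $s<0$, and so are locally nilpotent. If $W_S/\sum g_jW_S$ were finite-dimensional, then $W_S$ would be finitely generated over the $g_j$ by the graded Nakayama lemma, and hence finite-dimensional. So this quotient is infinite-dimensional.

Choose increasing sets $S_k$ whose spans exhaust $W$. For each $k$, choose a nonzero bihomogeneous functional of weight at least $k$ on $W_{S_k}/\sum g_jW_{S_k}$. The resulting vector of $\mathbb W$ has $\bar s\le s'<0$ and slope less than $s$. This contradicts minimality.

Hence $s=-1$. Take $s'=0$, and apply Lemma \ref{lem:key} to a finite set $\Sigma$ as in Lemma \ref{lem:bound}(1). Then $\Sigma$ is bounded at $\varphi'_k\in W^\vee$ for almost all $k$. Since $\beta_i[-p_i]$ is injective on $W^\vee$, every $a$ is bounded at these $\varphi'_k$. For $e(a)>0$ we get $\varphi'_k(a)=\varphi'_k(a[0]\vac)=0$. So there is a fixed $j$ such that almost all $\varphi_k$ are supported on $W_{j,\bullet}$.

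By Theorem \ref{thm:pos}, $\gr W_{j,\bullet}$ is a submodule of a finite $\C[y]^\Gamma$-module. Thus $W_{j,\bullet}$ is finitely generated over the operators $\bb_i[0]$. Since $\bar s(\varphi)<0$, almost all $\varphi_k$ vanish on $\sum_i\bb_i[0]^NW_{j,\bullet}$ for a fixed $N$. This subspace has finite codimension, so the weights of these $\varphi_k$ are bounded. This is a contradiction.
\end{proof}

\begin{prp}\label{prp:nil}
The kernel of $\sigma\colon R_W\to\C[\cM_\Gamma]$ is nilpotent.
\end{prp}

\begin{proof}
It suffices to show that every algebra homomorphism $\varepsilon\colon R_W\to\C$ kills $\ker\sigma$. By \eqref{eq:hyp}, we may assume that all $\varepsilon(\beta_i)$ vanish. Regard $\varepsilon$ as a constant sequence in $\mathbb W$, generating a submodule $M$. Then $s=s(\varepsilon)<0$ and $\bar s(\varepsilon)\le0$.

Li's filtration \cite{Li05} satisfies $F^pW=W$ for $p\le0$, $F^1W=C_2(W)$ and $b[t]F^pW\subset F^{p+t}W$. So a monomial $\varepsilon\,a_1[t_1]\cdots a_n[t_n]$ vanishes when $\sum t_j>0$. By \eqref{eq:comm}, the operator $a[0]-\varepsilon(a)$ maps such a monomial to a sum of monomials with larger $\sum t_j$. It is therefore locally nilpotent on $M$.

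Let $a\in\ker\sigma$ be homogeneous and nonzero. Then $e(a)>0$, so $\lambda(a)<0$ for $s'=0$. By Lemma \ref{lem:key}, $a[0]$ kills a nonzero vector of $M$. Hence $\varepsilon(a)=0$.
\end{proof}

\subsection{Induction on the rank}
\begin{thm}\label{thm:var}
Assume \eqref{star}. Then $R_W$ is finitely generated and $(R_W)_{\rm red}=\sigma(W)$. The Poisson morphism $\cM_\Gamma\to X_W$ is finite, birational and bijective, and $X_W$ has finitely many symplectic leaves.
\end{thm}

\begin{proof}
We use induction on $\dim\h$. Condition \eqref{star} passes to parabolic subgroups. The assertions hold for the trivial group and are compatible with products. So let $\Gamma$ be irreducible and nontrivial. The assertions hold for $(\Gamma_\Lambda,\h)$ whenever $\Lambda\ne0$, and the corresponding $Y_\Lambda$ form an \'etale cover of $X\setminus0$. Lemma \ref{lem:base}, formula \eqref{eq:local} and faithfully flat descent give \eqref{eq:hyp}. By Theorem \ref{thm:red}, $W$ is simple. Propositions \ref{prp:fin} and \ref{prp:nil} prove the first two assertions.

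The morphism is finite because $\sigma(W)\supset B$. It is birational because $\sigma(\cU)=\cO(\h^\circ)[y]$. It is injective over $X\setminus0$ by induction, and over $0$ because $\sigma(W)\supset\C[y]^\Gamma$. Hence it is bijective.

For the last assertion, it suffices to show that every irreducible closed Poisson subvariety $Z\subset X_W$ is generically symplectic. This follows by induction unless $Z$ lies over $0\in X$. In that case $\sigma(J)=\sum x_ky_k$ vanishes on $Z$. So do its brackets with the $\sigma(\bb_i)$, which are nonzero multiples of the $\sigma(\bb_i)$. Thus $Z$ is a point.
\end{proof}

\section{The groups $G(m,m,n)$}\label{s:G}

Let $\Gamma=G(m,m,n)$ act on $\C^n$, with $n\ge2$. Its hyperplanes are $x_i=\zeta x_j$ with $\zeta^m=1$. Its parabolic subgroups of rank two are of type $A_1\times A_1$, $A_2$ or $G(m,m,2)$. They are real, so \eqref{star} holds. By Theorem \ref{thm:var}, it remains to show that $A\ceq\sigma(W)$ is all of $\C[\cM_\Gamma]$. We know that $A$ contains $\C[x]^\Gamma$, $\C[y]^\Gamma$ and $\sum x_iy_i$. Put $P_{a,b}\ceq\sum_ix_i^ay_i^b$.

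\subsection{Polarizations}
The fermions provide the following operation, a variant of the generalized polarizations of \cite{Hun}.

\begin{lem}\label{lem:circ}
If $F,F'\in A$, then $F\circ F'\ceq\sum_i(\pd F/\pd y_i)(\pd F'/\pd x_i)\in A$.
\end{lem}

\begin{proof}
Let $v,v'\in W$ lift $F,F'$. The vectors $G^+_{(0)}v$ and $dv'$ lie in $W\cap\cU^{\ge1/2}$. Their components of twist $\frac12$ are $-\sum(\pd F/\pd y_i)\chi_i$ and $\sum(\pd F'/\pd x_i)\psi_i$. By \eqref{eq:twist} and $\chi_i(z)\psi_j(w)\sim-\delta_{ij}(z-w)^{-2}$, we get $\sigma\bigl((G^+_{(0)}v)_{(1)}dv'\bigr)=F\circ F'$.
\end{proof}

\begin{lem}\label{lem:power}
If $a\equiv b\pmod m$, then $P_{a,b}\in A$.
\end{lem}

\begin{proof}
We have $P_{2,2}\circ P_{a,b}=2aP_{a+1,b+1}$ and $P_{a,b}\circ P_{2,2}=2bP_{a+1,b+1}$. So it suffices to treat $P_{2,2}$. For $n=2$ it equals $P_{1,1}^2-2(x_1x_2)(y_1y_2)$.

For $n\ge3$, apply the lifting procedure. A polynomial defect of twist one is a combination of the $y_k\pd x_l$, $x_k\pd y_l$ and $\psi_k\chi_l$. Take coordinates adapted to $H$, with $x_1=\alpha_H$ and the others fixed by $\Gamma_H$. Mixed terms are excluded by invariance, and terms with $k,l>1$ lie in $\gr W_H$. Hence
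\[
 \rho_H\equiv C_1\,y_1\pd x_1+C_2\,x_1\pd y_1+C_3\,\psi_1\chi_1\pmod{\gr W_H}.
\]
The hyperplanes form a single orbit, so the constants may be taken independent of $H$. Subtracting the $GL(\h)$-invariant $\sum_k(C_1y_k\pd x_k+C_2x_k\pd y_k+C_3\psi_k\chi_k)$ removes all these defects. There are no further defects, since $\cP$ has no element of bidegree $(2,2)$ and twist at least two.
\end{proof}

For $0<j<m$, call the $S_n$-orbit sum of a monomial $v_1\cdots v_n$ \emph{minimal} if $v_i\in\{x_i^j,y_i^{m-j}\}$ for all $i$.

\begin{lem}\label{lem:gen}
If $A$ contains the minimal invariants, then $A=\C[\cM_\Gamma]$. This is the case for $n=2$.
\end{lem}

\begin{proof}
The invariants are spanned by the orbit sums of the monomials $\prod_iu_iv_i$. Here each $u_i$ has the form $x_i^ay_i^b$ with $a\equiv b\pmod m$, and the $v_i$ are as above for some $j$, or all equal to $1$. We use induction on the number of nonconstant $u_i$. Put $u=x^ay^b$ with $a\equiv b$. By Lemmas \ref{lem:circ} and \ref{lem:power}, $A$ is stable under
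\[
 P_{a,b}=\sum_iu(x_i,y_i)\qquad\text{and}\qquad\frac1{b+1}P_{a+1,b+1}\circ(-)=\sum_iu(x_i,y_i)\,x_i\pd_{x_i}.
\]
Apply these to an orbit sum, and discard the terms covered by the induction hypothesis. The first operator inserts $u$ at every position with $u_i=1$. The second inserts it, with coefficient $j$, only at those where moreover $v_i=x_i^j$. Their combinations give all orbit sums with one more nonconstant $u_i$.

For $n=2$, the minimal invariants are $(x_1x_2)^j$, $(y_1y_2)^{m-j}$ and $x_1^jy_2^{m-j}+x_2^jy_1^{m-j}$, up to scalars. The last is obtained from $x_1^m+x_2^m$ by applying $y_1y_2\circ(-)$ repeatedly.
\end{proof}

\subsection{Lifting the minimal invariants}
\begin{thm}\label{thm:Gmmn}
For $\Gamma=G(m,m,n)$, the map $\sigma$ induces an isomorphism of Poisson algebras $(R_W)_{\rm red}\simeq\C[\cM_\Gamma]$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:gen}, we may assume $m\ge2$ and $n\ge3$, and we must lift a minimal invariant $F$. The group $T$ of diagonal matrices of $m$-th roots of unity normalizes $\Gamma$ and acts on $F$ by a character $\tau$. Say that a vector has the \emph{type of $F$} if it has ghost degree zero, the bidegree $(e,\eb)$ of $F$, and $T$-character $\tau$. We claim that
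\begin{equation}\label{eq:min}
 \cP\text{ has no nonzero element of positive twist of the type of }F.
\end{equation}
For a monomial of this type, let $q_i$ be the number of factors $\pd^kx_i,\pd^k\psi_i$ minus the number of factors $\pd^ky_i,\pd^k\chi_i$. Then $q_i\equiv j\pmod m$ and $\sum q_i=e-\eb$. By convexity, $\sum|q_i|$ is smallest when all $q_i\in\{j,j-m\}$, as for $F$, and then it equals $e+\eb$. On the other hand, a monomial of twist $t$ has exactly $e+\eb-2t$ factors. So $t=0$, which proves \eqref{eq:min}.

Run the lifting procedure $T$-equivariantly. Let $a$ be $k$-regular of the type of $F$, with $\sigma(a)=F$ and polynomial defects. It suffices to show that $\rho_H\in\gr W_H$ for the hyperplanes containing $\Lambda=\{x_1=x_2=0\}$. We use the notation of Step 2 in the proof of Proposition \ref{prp:poly}, where now $\Gamma_\Lambda=G(m,m,2)$.

Expand a function on $Y_\Lambda$ as a power series in $x_1x_2$ and $x_1^m+x_2^m$, with coefficients in $\cO(\Lambda\cap\h_\Lambda)$. Apply to the coefficients a graded, $T$-equivariant linear projection onto $\cO(\Lambda)$. Almost all coefficients have negative degree, so we obtain a projection $\cO(Y_\Lambda)\to\cO(\h/\Gamma_\Lambda)$ which is linear over $\cO(\h'/\Gamma_\Lambda)$. The $\cO(\Lambda)$-module $\cF(\Lambda)$ is free on the monomials in its other variables. We therefore get a projection
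\[
 \pi\colon\cU\longrightarrow\cU'\otimes\cF(\Lambda).
\]
It preserves types and the twist filtration, and it maps $W_H$ to $W'_H\otimes\cF(\Lambda)$ for $H\supset\Lambda$. Thus $\pi(a)$ is $k$-regular for $(\Gamma_\Lambda,\h)$. It has the same polynomial defects $\rho_H$, and $\sigma(\pi(a))=F$.

By the case $n=2$, there is $a'\in W_{\Gamma_\Lambda}$ of the type of $F$ with $\sigma(a')=F$. The vector $\pi(a)-a'$ is $k$-regular for $\Gamma_\Lambda$ and has no component of twist zero. By \eqref{eq:lead} and \eqref{eq:min}, it lies in $\cU^{\ge k}$. Its component $v$ of twist $k$ is congruent to $\rho_H$ modulo $\gr W_H$ for each $H\supset\Lambda$. So $v$ has no pole along these hyperplanes, and by construction it has no other poles. By \eqref{eq:min}, $v=0$. Hence $\rho_H\in\gr W_H$, as required.
\end{proof}

\end{document}
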